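\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Mean}{{\bf E}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\zero}{{\bf 0}}
\newcommand{\pty}{{\oplus}}
\newcommand{\ptyc}{{\overline{\oplus}}}
\newcommand{\triv}{\{\zero,\one,\pty,\ptyc\}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Learning symmetric $k$-juntas in time $n^{k^{1/3+o(1)}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a symmetric boolean function on $k$ variables which is neither constant nor a parity has a non-zero Fourier coefficient of order between $1$ and $O(k^{1/3}\log^{2/3}k)$. Symmetric $k$-juntas can therefore be learned from uniform examples in time $n^{O(k^{1/3}\log^{2/3}k)}$, up to a factor polynomial in $2^k$. The previous bound, due to Shpilka and Tal, was $O(\sqrt k)$ plus the largest prime gap up to $k$, which gives $O(k^{0.525})$. The exponent $1/3$ was known only for balanced functions, by recent work of Sun and Wang. Our result follows from a theorem on polynomials: if $P(0),\dots,P(N)$ are integers of absolute value at most $H$, then the degree of $P$ is either at most $\log_2H$ or at least $N-O(N^{1/3}\log^{2/3}(NH))$. For almost all $k$ we improve the Fourier bound further, to $O(k^{1/3})$.
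\end{abstract}

\section{Introduction}

A $k$-junta is a boolean function of $n$ variables whose value is determined by an unknown set of at most $k$ of them. The task of recovering such a function from its values at uniformly random points was proposed by Blum and Langley~\cite{BL} as a model of learning when most of the data is irrelevant. Trying every set of $k$ variables costs about $n^k$ steps. Mossel, O'Donnell and Servedio~\cite{MOS} were the first to reduce the exponent by a constant factor.

This paper is about juntas that are {\em symmetric} in their relevant variables. They can be learned by searching for a non-zero Fourier coefficient (see Section~\ref{sec:prelims}). The search takes time about $n^{t(k)}$, where $t(k)$ is the answer to the following question.
\begin{quote}
For how many consecutive orders $1,2,3,\ldots$ must one examine the Fourier coefficients of a symmetric boolean function on $k$ variables, not a constant or a parity, to be sure of meeting one that is not zero?
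\end{quote}

The first bounds on $t(k)$ were $2k/3$~\cite{MOS} and $3k/31$~\cite{LMMV}. Kolountzakis, Markakis and Mehta~\cite{KMM} obtained $O(k/\log k)$; see also~\cite{KLMMV}. Shpilka and Tal~\cite{ST} then proved $t(k)=O(\Gamma(k)+\sqrt k)$, where $\Gamma(k)$ is the largest gap between consecutive primes up to $k$. This is $O(k^{0.525})$ by~\cite{BHP}, and no information about primes can take it below $\sqrt k$. Here we prove
$$
t(k)=O(k^{1/3}\log^{2/3}k)
$$
for all $k$ (Theorem~\ref{th:main}), and $t(k)=O(k^{1/3})$ for all $k$ outside a set of density zero (Theorem~\ref{th:almost}).

More was known about {\em balanced} functions. For these the question is equivalent to asking how far below $N$ the degree of a non-constant polynomial with two values on $\{0,\dots,N\}$ can be. Von zur Gathen and Roche~\cite{GR} bounded this deficit by a prime gap, and Sun and Wang~\cite{SW} recently bounded it by $O(N^{1/3}\log^{2/3}N)$. As Sun and Wang point out, their result does not cover unbalanced functions, which lead to polynomials with three values. For larger ranges, Cohen, Shpilka and Tal~\cite{CST} showed that a non-linear polynomial with integer values of size $O(N^{1.475-\epsilon})$ has deficit $o(N)$. Our Theorem~\ref{th:poly} treats integer values of any size. It contains the theorem of Sun and Wang, with the same bound, and it gives a power saving in the theorem of Cohen, Shpilka and Tal just quoted.

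\subsection*{Techniques}

Following~\cite{KMM}, we pass from the function to a polynomial with values in $\{-1,0,1\}$. If its degree is too small, a certain signed measure has a block of consecutive vanishing moments. We show that almost all earlier moments must vanish too.

The outline of the argument is shared with~\cite{SW}, the closest earlier work. The pigeonhole principle gives a linear recurrence with small integer coefficients which the values satisfy near the middle of the range. A test function isolates the first place where the recurrence fails. To make the test compatible with the vanishing moments, one cancels the nearby roots of the recurrence and controls the others by a contour integral. Isolating a first non-zero coefficient with a polynomial of low degree is also the method of Borwein, Erd\'elyi and K\'os~\cite{BEK}.

Sun and Wang follow one minimal recurrence through the whole range. This requires Hankel determinants, a Dobrowolski-type height bound for its roots, and finally a proof that the two-valued sequence is periodic. Our main new step is a {\em doubling lemma} (Lemma~\ref{lm:double}) which replaces all of these. A long interval of validity for a recurrence forces many more moments to be very small. These small moments in turn allow us to discard the recurrence and choose a shorter one. In the end the recurrence is so short that linear algebra finishes the proof. We use nothing about the values except that they are integers of bounded size, and Theorem~\ref{th:main} uses no primes.

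\section{Preliminaries}
\label{sec:prelims}

\subsection*{Symmetric Juntas}
The {\em weight} of $x\in\{0,1\}^k$ is $x_1+\dots+x_k$. A function $f:\{0,1\}^k\to\{0,1\}$ is {\em symmetric} if it depends only on the weight, and we write $f_j$ for its value at weight $j$. The constant functions are denoted $\zero,\one$, and parity and its complement are denoted $\pty,\ptyc$. A {\em symmetric $k$-junta} is a function on $\{0,1\}^n$ obtained by applying a symmetric function to at most $k$ of the coordinates.

\subsection*{Fourier Transform}
For $S\subseteq\{1,\dots,k\}$ put $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ and $\hat f(S)=\Mean[f\chi_S]$, the mean being taken over uniform $x$. The {\em order} of this coefficient is $|S|$. As in~\cite{LMMV}, we call $f$ {\em $t$-null} if all its coefficients of orders $1,\dots,t$ are zero. In that case
\begin{equation}\label{eq:null}
\Mean[fV]=\mu\,\Mean[V],\qquad \mu=\Mean[f],
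\end{equation}
for every polynomial $V(x_1,\dots,x_k)$ of degree at most $t$, because $V$ is a linear combination of the $\chi_S$ with $|S|\le t$.

\subsection*{Fourier-based Learning}
The learner receives pairs $\langle x,f(x)\rangle$ with $x\in\{0,1\}^n$ uniform and independent, and has to output $f$ exactly with probability at least $1-\delta$. Each Fourier coefficient of a $k$-junta is a multiple of $2^{-k}$, so it can be found exactly by sampling. A non-zero coefficient involves only relevant variables. For a symmetric junta, the non-zero coefficients of any one positive order, if there are any, involve all the relevant variables. Constants and parities are learned separately by Gaussian elimination. This gives the following.

\begin{fact}[\cite{MOS}, {\cite[Section 2]{KMM}}]\label{fact:learn}
Suppose that no symmetric function on at most $k$ variables, apart from $\zero,\one,\pty,\ptyc$, is $t$-null. Then symmetric $k$-juntas can be learned exactly in time $n^t\,\mathrm{poly}(2^k,n,\log(1/\delta))$.
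\end{fact}

\section{Main Section}

\subsection{A Reformulation}

Let $f$ be symmetric and $t$-null. Taking for $V$ in \eqref{eq:null} the indicator of an assignment to at most $t$ variables, we get
\begin{equation}\label{eq:window}
\sum_j\binom Nj f_{\nu+j}=2^N\mu\qquad(k-t\le N\le k,\quad 0\le\nu\le k-N).
\end{equation}
We write $\Delta P(x)=P(x+1)-P(x)$. The next reduction is from~\cite{KMM}.

\begin{lemma}\label{lm:reduce}
Let $f\notin\triv$ be symmetric and $t$-null, with $1\le t<k$. Then there is a non-constant polynomial $P$ of degree at most $k-1-t$ whose values at $0,\dots,k-1$ lie in $\{-1,0,1\}$.
\end{lemma}
\begin{proof}
Let $P$ be the polynomial of degree at most $k-1$ with $P(j)=(-1)^j(f_{j+1}-f_j)$ for $0\le j\le k-1$. Subtracting consecutive equations \eqref{eq:window} with $N=k-t$ shows that $\Delta^{k-t}P$ vanishes at $0,\dots,t-1$. Its degree is less than $t$, so it is zero, and $\deg P\le k-1-t$. If $P\equiv0$ then $f$ is constant. If $P\equiv\pm1$ then $f_j$ alternates and $f$ is $\pty$ or $\ptyc$.
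\end{proof}

\subsection{A bound of $O(k^{1/3}\log^{2/3}k)$}

Our main result is the following.

\begin{theorem}\label{th:main}
For an absolute constant $C$ and all $k\ge2$, each symmetric boolean function $f\notin\triv$ on $k$ variables has $\hat f(S)\ne0$ for some $S$ with $1\le|S|\le Ck^{1/3}\log^{2/3}k$.
\end{theorem}

By Lemma~\ref{lm:reduce}, this follows from the case $N=k-1$, $H=1$ of the next theorem (small $k$ being absorbed in the constant).

\begin{theorem}\label{th:poly}
There is an absolute constant $C$ with the following property. Let $N\ge2$ and $H\ge1$, and let $P$ be a real polynomial whose values at $0,\dots,N$ are integers of absolute value at most $H$. Then
$$
\deg P\le\log_2H\qquad\mbox{or}\qquad\deg P\ge N-CN^{1/3}\log^{2/3}(NH).
$$
\end{theorem}

We restate the problem in terms of moments. Put $y=\cos^2(\phi/2)$. The even trigonometric polynomials in $\phi$ are exactly the polynomials in $y$, and the two notions of degree agree. Given $g=\sum_{x\in\ZZ}g_xe^{ix\phi}$, a finite sum with $g_x=g_{-x}\in\ZZ$, define
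$$
L(F)=\frac1{2\pi}\int_{-\pi}^{\pi}Fg\,d\phi .
$$

\begin{proposition}\label{pr:gap}
There is an absolute constant $C_0$ with the following property. Let $M\ge3$ and $\tau$ be integers, and suppose that
$$
\lambda\ge\log M,\qquad\sum_x|g_x|\le e^\lambda,\qquad C_0(M\lambda^2)^{1/3}\le\tau\le M.
$$
If $L(y^j)=0$ for $M\le j\le M+\tau$, then $L(y^j)=0$ for $\tau\le j\le M+\tau$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:poly} from Proposition~\ref{pr:gap}]
We may assume that $D=\deg P\ge1$. Put
$$
\lambda=\log(2NH),\quad \tau=\lceil C_0(N\lambda^2)^{1/3}\rceil,\quad J=\lfloor(N-1)/2\rfloor,\quad M=J-\tau.
$$
If $\tau>N/10$ or $D\ge2M$, the second alternative holds for a suitable $C$. So assume $\tau\le N/10$ and $D<2M$. Then $M\ge3N/10\ge\max(3,\tau)$.

For $c\in\{J,J+1\}$ let $g_x=(-1)^x(P(c+x)+P(c-x))$ when $|x|\le J$, and $g_x=0$ otherwise. Then $\sum|g_x|\le2NH$. For $0\le j\le J$ we have
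$$
4^jL(y^j)=\sum_x\binom{2j}{j+x}g_x=2(-1)^j(\Delta^{2j}P)(c-j).
$$
This is zero for $M\le j\le J$, hence for $\tau\le j\le J$ by the proposition. If $D\ge2\tau$ we may take $j=\lfloor D/2\rfloor$. Then $\Delta^{2j}P$ is a non-zero polynomial of degree at most $1$ with the two roots $J-j$ and $J+1-j$, which is impossible. So $D<2\tau\le N/5$.

The constant $\Delta^DP$ is a non-zero integer. The $D$-th difference of $P$ at $0$ with step $4$ equals $4^D\Delta^DP$, and its absolute value is at most $2^DH$. Therefore $2^D\le H$.
\end{proof}

It remains to prove Proposition~\ref{pr:gap}, whose hypotheses we assume for the rest of this subsection.

\medskip
\noindent{\bf Notation.}\\
1. A large absolute constant $K\ge400$ is fixed in Lemma~\ref{lm:short}, and $C_0$ is taken sufficiently large in terms of $K$. Constants implied by $O(\cdot)$ never depend on $C_0$. They may depend on $K$ only after it has been fixed.\\
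2. Put $\Lambda=(M\lambda^2)^{1/3}$. The hypotheses give $M\ge C_0$ and $\log C_0\le\lambda\le\Lambda\le\tau/C_0$. We will often use
\begin{equation}\label{eq:scale}
\lambda\sqrt{M/T}=\Lambda\sqrt{\Lambda/T}\le\Lambda\qquad(T\ge\tau).
\end{equation}
3. Put $\zeta=M(1-y)=M\sin^2(\phi/2)$. Polynomials in $y$ are also regarded as polynomials in the complex variable $\zeta$, and $B(\zeta)$ denotes the value at $\zeta$. For real $\phi$ we have $0\le\zeta\le M$, $y^M\le e^{-\zeta}$ and $|g|\le e^\lambda$. The vanishing of the moments says that
\begin{equation}\label{eq:exact}
L(y^MB)=0\qquad\mbox{whenever }\deg B\le\tau.
\end{equation}
4. For $0\le v\le M$ and $s=v/M$ put
$$
W(v)=\inf_{\sigma\ge0}\,\cosh^{2M}(\sigma/2)\,e^{-v\sigma}=\bigl((1+s)^{1+s}(1-s)^{1-s}\bigr)^{-M}.
$$
For $v<M$ the infimum is attained at $\tanh(\sigma/2)=s$. We have
\begin{equation}\label{eq:W}
e^{-2v^2/M}\le W(v)\le e^{-v^2/M}.
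\end{equation}

\medskip
We need an approximate form of \eqref{eq:exact} for polynomials of all degrees. Let
$$
\|B\|=\sup_{\zeta\in\CC}|B(\zeta)|\,e^{-|\zeta|/1000}.
$$
Call a number $T$ {\em admissible} if $|L(y^MB)|\le e^{-T}\|B\|$ for every polynomial $B$. Any number below an admissible one is admissible.

\begin{lemma}\label{lm:base}
The number $\tau$ is admissible.
\end{lemma}
\begin{proof}
Write $B=\sum_jB_j\zeta^j$. Cauchy's estimate on $|\zeta|=1000j$ gives $|B_j|\le\|B\|(e/(1000j))^j$ for $j\ge1$. The terms with $j\le\tau$ contribute nothing, by \eqref{eq:exact}. Since $e^{-\zeta}\zeta^j\le(j/e)^j$ for $\zeta\ge0$, the others contribute at most $e^\lambda\|B\|\sum_{j>\tau}1000^{-j}\le e^{-\tau}\|B\|$.
\end{proof}

Next we attach to each scale $T$ a recurrence that the $g_x$ satisfy near $x=0$. The construction is Siegel's pigeonhole argument. Note that the recurrence gets shorter as $T$ grows.

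\begin{lemma}\label{lm:siegel}
Let $\tau\le T\le M$ and $u_0=\lceil K\lambda M/T\rceil$. There is a non-zero polynomial $A$, of degree less than $2u_0\le4K\lambda M/T$, such that:
\begin{itemize}
\item[(a)] $Ag=\sum_xb_xe^{ix\phi}$, where $b_x=b_{-x}\in\ZZ$, $\sum_x|b_x|\le e^{4\lambda}$, and $b_x=0$ for $|x|<u_0$;
\item[(b)] $\log|A(\zeta)|\le3\Lambda+8K\Lambda\sqrt{|\zeta|/T}$ for all $\zeta\in\CC$;
\item[(c)] $|A(\zeta_1)|\ge e^{-5\Lambda}$ for some $\zeta_1\in[0,T]$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $u_0\le2K\lambda M/T\le M$. Let $Y=\lfloor4e^\lambda\rfloor$ and consider the sums $\sum_{0\le j<2u_0}2a_j\cos j\phi$ with $a_j\in\{0,\dots,Y\}$. The product of such a sum with $g$ has integer Fourier coefficients of absolute value at most $2Ye^\lambda$. As $(Y+1)^{2u_0}>(4Ye^\lambda+1)^{u_0}$, two of these products have the same coefficients at $x=0,\dots,u_0-1$. Let $A$ be the difference of the two sums. The absolute values of its Fourier coefficients add up to at most $16Me^\lambda\le e^{3\lambda}$. This gives (a).

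For complex $\phi$ we have $|\sin(\phi/2)|\ge|\im\phi|/2$. Hence
$$
\log|A(\zeta)|\le3\lambda+2u_0|\im\phi|\le3\lambda+4u_0\sqrt{|\zeta|/M},
$$
and (b) follows from \eqref{eq:scale}.

Up to a power of $e^{i\phi}$, $A$ is a non-zero integer polynomial in $e^{i\phi}$. By Jensen's formula the mean of $\log|A|$ over $-\pi\le\phi\le\pi$ is non-negative. On the arc $|\phi|\le2\sqrt{T/M}$ we have $\zeta\le T$. If (c) failed, the mean would be at most $3\lambda-(10/\pi)\Lambda\sqrt{T/M}$, which is negative by \eqref{eq:scale}.
\end{proof}

We call the least $u\ge0$ with $b_u\ne0$ the {\em first failure} of $A$, and put $u=\infty$ if there is none. Thus $u\ge u_0\ge K\lambda$. Since $b_u$ is an integer, it is large enough to be detected by a test function.

\begin{lemma}\label{lm:test}
Let $A$ be as in Lemma~\ref{lm:siegel}, with first failure $u\le M$. There are an integer $d\le390\lambda M/u$ and a polynomial $\Psi$ of degree at most $d$ such that
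\begin{gather}
|L(y^MA\Psi)|\ge e^{-2\lambda}W(u),\label{eq:lower}\\
\log|\Psi(\zeta)|\le O(d+\Lambda)+3(d^2|\zeta|)^{1/3}\qquad(\zeta\in\CC).\label{eq:psi}
\end{gather}
\end{lemma}
\begin{proof}
Put
$$
r=\lceil5\lambda\rceil,\quad q=\lceil64M/u\rceil,\quad d=rq,\quad X=16Md,\quad M'=M+d.
$$
Then $d\le390\lambda M/u\le M$. Write $y^{M'}=\sum_xw_xe^{ix\phi}$, so that $w_x=4^{-M'}\binom{2M'}{M'+x}$. For $0\le x<M'$ we have $w_{x+1}/w_x=(M'-x)/(M'+x+1)\le e^{-(2x+1)/(4M)}$. Hence
\begin{equation}\label{eq:weights}
w_x\le w_u\,e^{-(x^2-u^2)/(4M)}\qquad(x\ge u).
\end{equation}
If $\tanh(\sigma/2)=u/M'$, the $2M'+1$ numbers $w_xe^{\sigma x}$ add up to $\cosh^{2M'}(\sigma/2)$, and the largest is the one with $x=u$. Hence
\begin{equation}\label{eq:wu}
w_u\ge W(u)/(4M+1)\ge e^{-2\lambda}W(u).
\end{equation}

{\em Construction.} Let $s_l=\sin^2(\pi l/q)$ and $F(\xi)=\prod_{l=1}^{q-1}(1-\xi/(Xs_l))$. This is a rescaled Fej\'er kernel: $F(X\sin^2\psi)=(\sin q\psi/(q\sin\psi))^2$, and $\prod_ls_l=q^24^{1-q}$. The first identity gives $|F(\xi)|\le X/(q^2\xi)$ for $0<\xi\le X$. The second gives $|F(\xi)|\le q^{-2}(4\xi/X)^{q-1}$ for $\xi>X$, and a similar bound for $\xi\le0$. Altogether,
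\begin{equation}\label{eq:F}
|F(\xi)|\le
\begin{cases}
\dfrac X{q^2\xi}\,e^{4q\xi/X}&(\xi>0),\\[2ex]
q^{-2}(4+4|\xi|/X)^{q-1}&(\xi\le0).
\end{cases}
\end{equation}
With $\xi_l=(u+l)^2-u^2\ge2ul$, define
$$
Q(\xi)=F(\xi)^r\prod_{l=1}^r\Bigl(1-\frac\xi{\xi_l}\Bigr),\qquad G=\sum_xG_xe^{ix\phi},\quad G_x=w_xQ(x^2-u^2).
$$
Then $\deg Q=d$. The even trigonometric polynomial $G$ has degree at most $M'$ and is obtained from $y^{M'}$ by a differential operator in $\phi$ of order $2d$. It therefore vanishes to order at least $2M$ at $\phi=\pi$. So $G=y^M\Psi$ with $\deg\Psi\le d$.

{\em Proof of \eqref{eq:lower}.} We have $G_u=w_u$, and $G_x=0$ for $u<x\le u+r$. For $x>u+r$ and $\xi=x^2-u^2$,
$$
\prod_{l=1}^r\Bigl|1-\frac\xi{\xi_l}\Bigr|\le\frac{\xi^r}{(2u)^rr!}\le\Bigl(\frac{e\xi}{2ur}\Bigr)^r.
$$
So \eqref{eq:F} and $e^2<8$ give
$$
|Q(\xi)|\le\Bigl(\frac{8eM}{uq}\Bigr)^re^{\xi/(4M)}\le e^{-r}e^{\xi/(4M)}.
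$$
By \eqref{eq:weights}, $|G_x|\le e^{-r}w_u$ for all $|x|>u$. It follows that
$$
|L(AG)|=\Bigl|\sum_xb_xG_x\Bigr|\ge2|b_u|w_u-e^{4\lambda-r}w_u\ge w_u,
$$
and \eqref{eq:lower} follows from \eqref{eq:wu}.

{\em Proof of \eqref{eq:psi}.} Put $U=u^2/M$. For $-u^2\le\xi\le0$,
$$
\prod_{l=1}^r|1-\xi/\xi_l|\le\binom{u+r}r\le\bigl(e(1+u/r)\bigr)^r.
$$
Also $q^{-2}(1+u/r)\le1+u/(dq)\le1+u^2/X$. With \eqref{eq:F} this yields $|Q(\xi)|\le(4+4u^2/X)^d\le(4+U/d)^d$. So for real $\phi$,
$$
|G|\le(4+U/d)^d+4Me^{-r}\le2(4+U/d)^d.
$$
On $0\le\zeta\le d/2$ we have $y^M\ge e^{-d}$, and hence $|\Psi|\le2e^d(4+U/d)^d$. By Bernstein's inequality, a polynomial of degree at most $d$ that is bounded by $1$ on $[-1,1]$ is bounded by $(2|z|+1)^d$ at every $z\in\CC$. Taking $z=4\zeta/d-1$ we get
$$
|\Psi(\zeta)|\le\bigl(200(1+U/d)(1+|\zeta|/d)\bigr)^d.
$$
Now use $\log(1+s)\le3s^{1/3}$ and $d^2U\le390^2\Lambda^3$.
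\end{proof}

Admissibility keeps the first failure away from the origin.

\begin{lemma}\label{lm:short}
Let $T\in[\tau,M]$ be admissible and let $A$ be as in Lemma~\ref{lm:siegel}. Then its first failure satisfies $u^2>MT/4$. If moreover $u\le M$, then the polynomial $\Psi$ of Lemma~\ref{lm:test} satisfies
\begin{equation}\label{eq:growth}
\deg\Psi=O(\Lambda),\qquad\log|A(\zeta)\Psi(\zeta)|\le O(\Lambda)\bigl(1+\sqrt{|\zeta|/T}\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $u^2\le MT/4$. Lemma~\ref{lm:test} applies, with $d\le390\lambda M/u_0\le390T/K$. For all $\zeta$,
$$
8K\Lambda\sqrt{|\zeta|/T}-\frac{|\zeta|}{2000}\le O(K^2\Lambda^2/T),\qquad3(d^2|\zeta|)^{1/3}-\frac{|\zeta|}{2000}\le O(d).
$$
By Lemma~\ref{lm:siegel}(b) and \eqref{eq:psi}, $\log\|A\Psi\|\le O(K^2\Lambda)+O(T/K)$, with constants independent of $K$. Fix $K$ so that the second term is at most $T/4$. Admissibility, \eqref{eq:lower} and \eqref{eq:W} give
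$$
e^{-2\lambda-T/2}\le|L(y^MA\Psi)|\le e^{-3T/4+O(\Lambda)}.
$$
This is false for large $C_0$, because $T\ge C_0\Lambda$.

So $u^2>MT/4$. If $u\le M$ it follows that $d\le780\lambda\sqrt{M/T}=780\Lambda\sqrt{\Lambda/T}$. Thus $d=O(\Lambda)$ and $(d^2|\zeta|)^{1/3}=O(\Lambda)(|\zeta|/T)^{1/3}$, which gives \eqref{eq:growth}.
\end{proof}

The next lemma goes in the opposite direction: a late first failure makes $L(y^MB)$ small. The bound is smaller than $W(v)$ by a factor exponential in $\tau$, and this margin comes from the exact relation \eqref{eq:exact}. Put
$$
\|B\|_T=\max\Bigl(\max_{|\zeta|\le300T}|B(\zeta)|,\ \max_{0\le\zeta\le M}e^{-\zeta/2}|B(\zeta)|\Bigr).
$$

\begin{lemma}\label{lm:transfer}
Let $\tau\le T\le M/100$ and let $A$ be as in Lemma~\ref{lm:siegel}, with first failure $u$. Let $v$ be an integer with $1\le v\le u$ and $v^2\le4MT$. Then every polynomial $B$ satisfies
$$
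|L(y^MB)|\le e^{-\tau/2}\,W(v)\,\|B\|_T.
$$
\end{lemma}
\begin{proof}
Assume $\|B\|_T=1$ and put $R=30T$. By \eqref{eq:W}, $W(v)\ge e^{-8T}$.

{\em The zeros of $A$.} Let $\alpha_1,\dots,\alpha_m$ be the zeros of $A$ in $|\zeta|\le2R$, with multiplicity. They lie within $3R$ of the point $\zeta_1$ of Lemma~\ref{lm:siegel}(c). By Lemma~\ref{lm:siegel}(b), $|A|\le e^{O(\Lambda)}$ on $|\zeta|\le10R$. Jensen's formula on the disc of radius $9R$ about $\zeta_1$ gives $m=O(\Lambda)$, so that $m\le\tau$. Let
$$
\tilde A(\zeta)=A(\zeta)\prod_{l=1}^m\frac R{\zeta-\alpha_l}.
$$
On $|\zeta|=3R$ we have $|\tilde A|\le|A|$, so $|\tilde A|\le e^{C_1\Lambda}$ on $|\zeta|\le3R$ for an absolute constant $C_1$. Also $|\tilde A(\zeta_1)|\ge3^{-m}e^{-5\Lambda}$. The function $C_1\Lambda-\log|\tilde A|$ is therefore non-negative and harmonic in $|\zeta|<2R$, and is $O(\Lambda)$ at $\zeta_1$. By Harnack's inequality,
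\begin{equation}\label{eq:harnack}
|\tilde A(\zeta)|\ge e^{-O(\Lambda)}\qquad(|\zeta|\le R).
\end{equation}

{\em Interpolation.} Let $Z(\zeta)=\zeta^{\tau-m}\prod_l(\zeta-\alpha_l)$, and let $I$ be the remainder of $B$ on division by $Z$. Since $\deg I<\tau$, \eqref{eq:exact} gives $L(y^MB)=L(y^M(B-I))$. By Hermite's formula, for $|\zeta|\le R$,
$$
\Bigl|\frac{B(\zeta)-I(\zeta)}{Z(\zeta)}\Bigr|
=\Bigl|\frac1{2\pi i}\oint_{|\omega|=10R}\frac{B(\omega)\,d\omega}{Z(\omega)(\omega-\zeta)}\Bigr|\le\frac{10}9(8R)^{-\tau}.
$$
This has two consequences. First, $h=(B-I)/A$ is holomorphic in $|\zeta|<2R$. As $Z/A=\zeta^{\tau-m}R^m/\tilde A$, \eqref{eq:harnack} gives
\begin{equation}\label{eq:h}
|h(\zeta)|\le8^{-\tau}e^{O(\Lambda)}\qquad(|\zeta|\le R).
\end{equation}
Second, on $|\zeta|\le R$ we have $|Z|\le(3R)^\tau$, so $|B-I|\le1$ and $|I|\le2$ there. Outside this disc it follows that $|I|\le2(|\zeta|/R)^\tau\le2e^{|\zeta|/2}$. Thus
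\begin{equation}\label{eq:BI}
|B(\zeta)-I(\zeta)|\le3e^{\zeta/2}\qquad(0\le\zeta\le M).
\end{equation}

{\em The integral.} Define $\Theta\in(0,\pi)$ by $M\sin^2(\Theta/2)=18T$. By \eqref{eq:BI}, the range $\Theta\le|\phi|\le\pi$ contributes to $L(y^M(B-I))$ at most $3e^{\lambda-9T}\le3e^{\lambda-\tau}W(v)$.

For the remaining range write $Ag=E(\phi)+E(-\phi)$, where $E(\phi)=\sum_{x\ge v}b_xe^{ix\phi}$. Since $y^Mh$ is even in $\phi$, the contribution of $|\phi|\le\Theta$ is
$$
\frac1\pi\int_{-\Theta}^\Theta y^Mh\,E\,d\phi.
$$
Let $\tanh(\sigma/2)=v/M$. As $v/M\le1/5$, we have $\sigma\le1$ and $M\sinh^2(\sigma/2)\le8T$. For $\phi=a+ib$ in the rectangle $|a|\le\Theta$, $0\le b\le\sigma$,
\begin{gather*}
|\zeta|=M\bigl(\sin^2(a/2)+\sinh^2(b/2)\bigr)\le26T<R,\\
|y|=\cos^2(a/2)+\sinh^2(b/2),\qquad|E(\phi)|\le e^{4\lambda-vb}.
\end{gather*}
So we may move the path of integration to the other three sides of the rectangle. On the top side, $|y^ME|\le e^{4\lambda}\cosh^{2M}(\sigma/2)e^{-v\sigma}=e^{4\lambda}W(v)$. On the vertical sides $|y|\le1-10T/M$, so $|y^ME|\le e^{4\lambda-10T}\le e^{4\lambda}W(v)$. By \eqref{eq:h} the integral is at most $8^{-\tau}e^{O(\Lambda)}W(v)$ in absolute value.

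The two contributions together are at most $e^{-\tau+O(\Lambda)}W(v)\le e^{-\tau/2}W(v)$.
\end{proof}

\begin{lemma}[Doubling]\label{lm:double}
If $T\in[\tau,M/100]$ is admissible, then so is $2T$.
\end{lemma}
\begin{proof}
Take $A$ from Lemma~\ref{lm:siegel}, with first failure $u$. Suppose that $u^2\le4MT$, so that $u\le M$, and let $\Psi$ be as in Lemma~\ref{lm:test}. From \eqref{eq:growth} and $\Lambda\le T$ we get $\|A\Psi\|_T\le e^{O(\Lambda)}$. Then \eqref{eq:lower} and Lemma~\ref{lm:transfer}, with $v=u$, give
$$
e^{-2\lambda}W(u)\le e^{-\tau/2+O(\Lambda)}W(u),
$$
which is false for large $C_0$.

So $u^2>4MT$, and Lemma~\ref{lm:transfer} applies with $v=\lfloor2\sqrt{MT}\rfloor$. Here $v^2\ge3MT$, so $W(v)\le e^{-3T}$. Every $B$ satisfies $\|B\|_T\le e^{0.3T}\|B\|$, and therefore $|L(y^MB)|\le e^{-2T}\|B\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:gap}]
Let $T=\max(\tau,8K\lambda M/\tau)$. If $T>\tau$ then $T\le8KM/C_0\le M/100$. So in either case $\tau\le T\le M$, and $T$ is admissible by Lemma~\ref{lm:base} and repeated use of Lemma~\ref{lm:double}.

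For this $T$, Lemma~\ref{lm:siegel} gives a polynomial $A$ with $\deg A<\tau/2$. Suppose that its first failure is at most $M$. By \eqref{eq:growth} we have $\deg\Psi=O(\Lambda)\le\tau/2$. Then $L(y^MA\Psi)=0$ by \eqref{eq:exact}, contrary to \eqref{eq:lower}. Hence $b_x=0$ for $|x|\le M$, and so
$$
L(y^jA)=0\qquad(0\le j\le M).
$$
Let $y^l$ be the lowest power of $y$ occurring in $A$; thus $l<\tau/2$. For $l\le j<M$, the equation $L(y^{j-l}A)=0$ expresses $L(y^j)$ as a linear combination of $L(y^{j+1}),\dots,L(y^{j+\tau})$. The moments of orders $M,\dots,M+\tau$ vanish, so downward induction gives $L(y^j)=0$ for $l\le j\le M+\tau$.
\end{proof}

Theorems~\ref{th:main} and~\ref{th:poly} are now proved. With Fact~\ref{fact:learn} we obtain:

\begin{corollary}
Symmetric $k$-juntas on $n$ variables can be identified exactly from uniform random examples, with probability at least $1-\delta$, in time
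$$
n^{O(k^{1/3}\log^{2/3}k)}\cdot\mathrm{poly}(2^k,n,\log(1/\delta)).
$$
\end{corollary}

\subsection{A bound of $O(k^{1/3})$ for almost all $k$}

When there are primes close to $k$ and to $k/2$, the logarithm can be removed. The congruences below are of the kind used in~\cite{GR,KMM,ST}. We combine them with moments of high order, in the classical manner of Chebyshev and Markov, where~\cite{KMM} uses the variance.

\begin{theorem}\label{th:almost}
There is an absolute constant $C$ with the following property. Let $Ck^{1/3}\le t\le k$, and suppose that there are odd primes $p,q$ with $k-t<p\le2q\le k-t/2$. Then $\zero,\one,\pty,\ptyc$ are the only $t$-null symmetric boolean functions on $k$ variables. In particular $t(k)=O(k^{1/3})$ for all $k$ outside a set of density zero.
\end{theorem}
\begin{proof}
Let $f\notin\triv$ be symmetric and $t$-null. Reducing \eqref{eq:window} with $N=p$ modulo $p$ gives $f_\nu+f_{\nu+p}\equiv2^p\mu$. So $s=f_\nu+f_{\nu+p}\in\{0,1,2\}$ is the same for all $0\le\nu\le k-p$.

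Suppose that $s=1$. Since $\binom{p-1}j\equiv(-1)^j$, \eqref{eq:window} with $N=p-1$ gives
$$
\sum_{j=0}^{p-1}(-1)^j(2f_{\nu+j}-1)\equiv0\pmod p\qquad(0\le\nu\le k-p+1).
$$
Each of these sums is odd and at most $p$ in absolute value, so it equals $\pm p$. Then $f_j$ alternates, which we have excluded.

Thus $f_j=s/2$ on $[0,k-p]\cup[p,k]$. Reducing \eqref{eq:window} with $N=2q$ modulo $q$ gives $s+2f_{\nu+q}\equiv2^{2q}\mu$ for $0\le\nu\le k-2q$. So $f_j$ is constant on $[q,k-q]$. Put $S=x_1+\dots+x_k-k/2$. After replacing $f$ by $1-f$ if necessary, we have $f=0$ whenever $|S|\le t/4$, while $\mu>0$.

Let $\kappa_j(S)$ be the orthonormal (Krawtchouk) polynomials of the distribution of $S$. They satisfy
$$
S\kappa_j=\beta_{j+1}\kappa_{j+1}+\beta_j\kappa_{j-1},\qquad\beta_j=\tfrac12\sqrt{j(k-j+1)}.
$$
Put $\ell=\lfloor t/16\rfloor$, $\gamma_j=\max(0,\ell-|j-2\ell|)$ and $\Phi=\sum_j(-1)^j\gamma_j\kappa_{2j}$. Then $\deg\Phi<6\ell$, $\Mean[\Phi^2]=\sum\gamma_j^2\ge\ell^3/2$, and
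$$
S\Phi=\sum_{\ell\le j<3\ell}(-1)^j(\gamma_j\beta_{2j+1}-\gamma_{j+1}\beta_{2j+2})\kappa_{2j+1}.
$$
The $\beta$'s that occur have order of magnitude $\sqrt{k\ell}$, and consecutive ones differ by $O(\sqrt{k/\ell})$. So each coefficient is $O(\sqrt{k\ell})$, and
$$
\Mean[S^2\Phi^2]=O(k\ell^2)=O(k/t)\,\Mean[\Phi^2].
$$
The polynomial $V=(t^2/16-S^2)\Phi^2$ has degree at most $t$, and $\Mean[V]>0$ if $C$ is large. But $V\le0$ wherever $f=1$. This contradicts \eqref{eq:null}.

For the last assertion take $t=\lceil Ck^{1/3}\rceil$. By a theorem of Selberg~\cite{Selberg}, the interval $(x,x+x^{1/4}]$ contains a prime for all integers $x$ outside a set of density zero. Apply this with $x=k-t$ to find $p$, and with $x=\lceil k/2-3t/8\rceil$ to find $q$.
\end{proof}

Theorem~\ref{th:almost} also gives $t(k)=O(\Gamma(k)+k^{1/3})$ for all $k$. It would thus remove the logarithm from Theorem~\ref{th:main} under Cram\'er's conjecture on prime gaps.

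\section{Discussion}

The statement one would most like to prove is $t(k)=O(1)$, a possibility raised in~\cite{KMM}. We have neither proved nor disproved it. It would imply the bounded degree deficit conjectured by von zur Gathen and Roche~\cite{GR}. For balanced functions Theorem~\ref{th:main} matches the bound of~\cite{SW} and does not improve it.

The exponent $1/3$ is forced on our argument at the first scale, $T=\tau$. There the estimate for the pigeonhole polynomial $A$ costs a factor $\exp(O(\lambda\sqrt{M/\tau}))$, and the vanishing moments gain a factor $\exp(-\tau)$. The gain exceeds the cost only when $\tau^3$ is a large multiple of $M\lambda^2$. The logarithm appears because the sequence $b_x$ has polynomial size even when $g_x$ is bounded. To improve the exponent by this method, one would need a different way to produce the first recurrence.

\end{document}
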